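\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathcal H^n}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\title[The two-piece property]{Area-minimizing boundaries in a half-space\\ (the two-piece property)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a hyperplane cuts an entire area-minimizing boundary in $\R^{n+1}$ into at most two pieces. More generally, every area-minimizing boundary in an open half-space is connected, and a half-space does not contain three disjoint inward minimizing sets of positive measure. The results hold in all dimensions, allow singularities, and require no boundary condition. The last one was previously known for subgraphs.
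\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
A classical theorem of Bombieri and Giusti \cite{BG} says that an area-minimizing boundary in $\R^{n+1}$ is connected. In the sphere more is true: by Ros's \emph{two-piece property} \cite{Ros,NZ}, an equator cuts a closed embedded minimal hypersurface into at most two pieces.

We ask whether area-minimizing boundaries in Euclidean space have the two-piece property. Equivalently, does each linear function have at most two nodal domains on such a boundary, one of each sign? Behind this is a question about a single half-space: how many disjoint perimeter minimizers can it contain?

Two examples limit what can be expected. The part of the catenoid $x_1^2+x_2^2=\cosh^2x_3$ in $\{x_1>1\}$ has two components. Next, let $\ell_1,\ell_2$ be independent linear functions. In the wedge $\{\ell_1>0,\ \ell_2>0\}$ the three sets
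\[
\{\ell_1+\ell_2<1\},\qquad \{\ell_1-\ell_2>1\},\qquad \{\ell_2-\ell_1>1\}
\]
are disjoint, and each minimizes perimeter. Thus:
\begin{itemize}
\item[1)] Vanishing mean curvature does not imply the two-piece property.
\item[2)] The half-space is a borderline domain, since three minimizers fit in every wedge of opening less than $\pi$.
\end{itemize}

\subsection{Main Result}
Let $n\ge2$ and let $H\subset\R^{n+1}$ be an open half-space. A set $E\subset H$ of locally finite perimeter is a \emph{minimizer} if $P(E;Q)\le P(F;Q)$ whenever $Q$ is open and $E\triangle F\Subset Q\Subset H$. It is \emph{inward minimizing} if this holds for those competitors with $F\subset E$. Nothing is prescribed on $\partial H$ or at infinity. We prove the following.
\begin{itemize}
\item \emph{The boundary in $H$ of a minimizer is connected} (Theorem \ref{t:conn}).
\item \emph{There are no three pairwise disjoint inward minimizing sets of positive measure in $H$} (Theorem \ref{t:three}).
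\end{itemize}
The first statement gives the two-piece property (Corollary \ref{c:two}). We treat it first because a single blow-up suffices. The second is harder, since one of the three sets may collapse onto $\partial H$ under rescaling. Two disjoint minimizers clearly exist, so the bound is sharp.

\subsection{Related results}
Two-piece and half-space intersection properties are known for free boundary minimal surfaces in a ball \cite{LM} and for self-shrinkers \cite{Br,CHHW}. Naff and Zhu \cite{NZ} treat these settings and the hemisphere by sending the boundary to infinity with a conformal change of metric. They trace this device to Ilmanen \cite{Il}. In our setting it produces the hyperbolic metric of $H$.

Entire area-minimizing boundaries are flat when $n\le6$, and the spherical theorem applies to cones with smooth link cut through the vertex. To our knowledge the general Euclidean question was open, although we have not seen it printed as a conjecture.

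For graphs, the counting question is Meeks' conjecture that at most two disjoint domains of $\R^n$ carry positive solutions of the minimal surface equation with zero boundary values. Li and Wang \cite{LW} and Tkachev \cite{Tk} obtained bounds depending on $n$, and Qiu and Yin \cite{QY} recently proved the conjecture. Theirs is the closest earlier work. The subharmonic function in Lemma \ref{l:sub}, the flatness in Lemma \ref{l:rigid}, and the doubling argument in Lemma \ref{l:notfull} are adapted from \cite{QY}. We give proofs in the generality needed here.

Disjoint subgraphs have disjoint projections, so one cannot lie underneath another. For general sets this does happen, and a set can then disappear in a blow-down while remaining close to its neighbor. Our main new ingredient, Lemma \ref{l:thin}, shows that in a configuration of three sets such a collapse forces extra growth.

\subsection{Applications}
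\subsubsection{Entire minimal graphs}
Let $u$ solve the minimal surface equation in $\R^n$. By Corollary \ref{c:two}, the set $\{u>\ell\}$ is connected for every affine function $\ell$. For $n=2$ this implies Bernstein's theorem: if $\ell$ is tangent at a saddle point, the Jordan curve theorem prevents $\{u>\ell\}$ and $\{u<\ell\}$ from both being connected. Unlike Bernstein's theorem, the connectedness persists for $n\ge8$.

\subsubsection{Boundary value problems}
Any set minimizing the sum of its perimeter in $H$ and an energy of its trace on $\partial H$ is a minimizer in our sense. Thus global capillary minimizers have connected interfaces, even for a variable contact angle.

The subgraph $\{0<z<u(x)\}$ of a positive solution with zero boundary values is inward minimizing, by calibration \cite[Lemma 2.2]{QY}. Hence Theorem \ref{t:three} contains the bound of two proved by Qiu and Yin.

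\subsection{Future directions}
Our proofs use the reflection symmetry of area, and we do not know whether the results extend to anisotropic perimeters. It is also natural to ask whether a harmonic function on a minimizing boundary in $H$, bounded in absolute value by the height, must be a multiple of the height. This would strengthen Theorem \ref{t:conn}.

\section{Connectedness in a half-space}

We write $X=(x,z)$, $H=\{z>0\}$ and $e=(0,1)$, and identify $\partial H$ with $\R^n$. Balls in $\R^{n+1}$ and $\R^n$ are denoted by $B_r$ and $B_r'$, and $\omega_n=|B_1'|$. A minimizer is represented by the open set $U$ of points near which it has full measure. Then $\Sigma_U:=\partial U\cap H$ is the support of its perimeter measure. We allow $U=\emptyset$ and $U=H$. The following facts are standard; see \cite{Gi,Ma} for the first two.

\begin{itemize}
\item[(M1)] $\Sigma_U$ is a smooth minimal hypersurface outside a closed set of zero $\mathcal H^{n-2}$ measure. A point of $\Sigma_U$ on the boundary of an open ball disjoint from $\Sigma_U$ is regular.
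\item[(M2)] Minimizers form a compact set in $L^1_{\rm loc}$. Along a convergent sequence the perimeter measures converge in $H$, and the boundaries converge locally in the Hausdorff sense. Near a regular point of the limit they are eventually single smooth graphs.
\item[(M3)] Each point of $\Sigma_U$ has a neighborhood meeting only one component of the regular set. If $U,V$ are disjoint minimizers, then $\Sigma_U$ and $\Sigma_V$ coincide near every common point. See \cite{Si,Il} and \cite[Theorem 2.2]{SWZ}.
\end{itemize}

Let $Q\subset\R^{n+1}$ be bounded and open, and compare $U$ with the set obtained by removing $Q\cap\{z>\eps\}$. Taking $Q$ to be a ball and letting $\eps\to0$ gives
\begin{equation}\label{e:area}
\Hn(\Sigma_U\cap B_r(X))\le C(n)r^n\qquad\text{for all }X\in\R^{n+1},\ r>0.
\end{equation}
So $\chi_U$ has a $BV$ trace on $\R^n$, which is the indicator function of a set $\tr U$. The density of $U$ relative to $H$ is $1$ at almost every point of $\tr U$, and $0$ at almost every other point of $\R^n$. For general $Q$ the same comparison gives
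\begin{equation}\label{e:comp}
\Hn(\Sigma_U\cap Q)\le \Hn(U\cap\partial Q)+|\tr U\cap\overline Q|.
\end{equation}

By a \emph{piece} we mean a nonempty, relatively open and closed subset of some $\Sigma_U$. For $X,Y\in H$ and a piece $Z$, put
\[
\rho(X,Y)=\frac{|X-Y|^2}{z(X)z(Y)},\qquad \rho_Z(X)=\min_{Y\in Z}\rho(X,Y).
\]
Then $\rho=4\sinh^2(d/2)$, where $d$ is the hyperbolic distance. It is invariant under dilations and horizontal translations, and the sets $\{\rho(X,\cdot)<\delta\}$ are Euclidean balls compactly contained in $H$. If $s,t$ are the heights of $X,Y$, then $(s-t)^2\le\rho st$, and so
\begin{equation}\label{e:heights}
s/t\le1+\sqrt\rho+\rho .
\end{equation}
We fix the bounded increasing function
\[
\psi(r)=\int_0^r\sigma^{\frac1{2n}-1}\exp(-2\sqrt\sigma-\sigma)\,d\sigma .
\]

The next lemma is a version of \cite[Lemma 3.1]{QY}, with a Euclidean proof.

\begin{lemma}\label{l:sub}
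Let $Z,Z'$ be disjoint pieces, let $\delta>0$, and define on $Z$
\[
h=z\,\big(\psi(\delta)-\psi(\rho_{Z'})\big)_+ .
\]
Then $h$ is subharmonic on the regular part of $Z$. Moreover, for all $0\le\zeta\in C_c^\infty(\R^{n+1})$, $X\in Z$ and $r>0$,
\begin{equation}\label{e:mv}
\int_Z h\,\Delta_Z\zeta\,d\Hn\ge0,\qquad h(X)\le\frac1{\omega_nr^n}\int_{Z\cap B_r(X)}h\,d\Hn .
\end{equation}
\end{lemma}

\begin{proof}
Let $X\in Z$ be regular, and let $Y\in Z'$ realize $\rho=\rho_{Z'}(X)>0$. By (M1), $Y$ is regular. Let $s,t$ be the heights of $X,Y$, and set $L=|X-Y|$ and $\omega=(X-Y)/L$. Write $v^*=v-2(v\cdot\omega)\omega$ for the reflection in $\omega^\perp$, and put
\[
p=\frac{2s}L\,\omega-e,\qquad q=\frac{2t}L\,\omega+e .
\]
Since $e\cdot\omega=(s-t)/L$, direct computation gives
\[
D_X\rho=\frac\rho s\,p,\qquad D_Y\rho=-\frac\rho t\,q,\qquad p^*=-q,\qquad |p|^2=1+\frac4\rho .
\]
Thus $T_YZ'=q^\perp=\{\eta^*:\eta\in p^\perp\}$.

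Let $G(X,Y)=|X-Y|^2/z(Y)=z(X)\rho(X,Y)$. Its second derivative in the direction $(\xi,v)$ is $\frac2t|\xi-v-L\omega\,(e\cdot v)/t|^2$. If $v\perp q$, then $L(e\cdot v)/t=-2\,\omega\cdot v$. Therefore
\begin{equation}\label{e:hess}
D^2G\big[(\xi,\eta^*),(\xi,\eta^*)\big]=\frac2t\,|\xi-\eta|^2\qquad\text{for }\xi\in\R^{n+1},\ \eta\in p^\perp .
\end{equation}

Let $b=|\nu\cdot p|/|p|$, where $\nu$ is the unit normal of $Z$ at $X$. Choose orthonormal bases $\xi_i$ of $T_XZ$ and $\eta_i$ of $p^\perp$ with $\xi_i=\eta_i$ for $i<n$ and $\xi_n\cdot\eta_n=b$. With $\lambda=(n-1+b)/n$, define near $X$ on $Z$
\[
\tilde\rho\Big(\exp_X\sum y_i\xi_i\Big)=\rho\Big(\exp_X\sum y_i\xi_i,\ \exp_Y\lambda\sum y_i\eta_i^*\Big),
\]
using the exponential maps of $Z$ and $Z'$. Then $\tilde\rho\ge\rho_{Z'}$ with equality at $X$, and at this point
\[
|\nabla\tilde\rho|^2=\rho(\rho+4)(1-b^2)/s^2 .
\]
Both hypersurfaces are minimal, so their second fundamental forms do not contribute to $\Delta_Z(z\tilde\rho)$ at $X$. By \eqref{e:hess},
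\[
\Delta_Z(z\tilde\rho)=\frac2t\sum_i|\xi_i-\lambda\eta_i|^2=\frac2t(1-b)\Big(2-\frac{1-b}n\Big)\le\frac2t\Big(2-\frac1n\Big)(1-b^2).
\]
Let $\mathcal Lf=z^{-1}\Delta_Z(zf)=\Delta_Zf+2\nabla\log z\cdot\nabla f$. Using \eqref{e:heights}, we find at $X$
\[
\mathcal L\tilde\rho\le\Big(1-\frac1{2n}\Big)\frac st\,\frac{|\nabla\tilde\rho|^2}\rho\le-\frac{\psi''(\rho)}{\psi'(\rho)}|\nabla\tilde\rho|^2 ,
\]
that is, $\mathcal L\psi(\tilde\rho)\le0$. Hence at each regular point, $h$ is touched from below by a smooth function with nonnegative Laplacian there, namely $z(\psi(\delta)-\psi(\tilde\rho))$ or $0$. So $h$ is subharmonic on the regular set.

Since $h$ is locally Lipschitz, (M1) shows that the singular set is removable. As $h\le Cz$, the weakly subharmonic function $(h-\eps)_+$ vanishes near $\partial H$. It therefore satisfies \eqref{e:mv}, by the first variation formula and the mean value inequality \cite{MS}. Let $\eps\to0$.
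\end{proof}

\begin{lemma}\label{l:rigid}
Let $Z,Z'$ be pieces, and suppose that $\rho$ attains a positive minimum $D$ on $Z\times Z'$. Then there are distinct hyperplanes $\Pi,\Pi'$ with $\Pi\cap H\subset Z$ and $\Pi'\cap H\subset Z'$, both meeting $H$. Either both are horizontal, or they intersect in an $(n-1)$-plane of $\partial H$. In the open slab or wedge $W\subset H$ between them, $\rho_Z<D$ and $\rho_{Z'}<D$.
\end{lemma}

\begin{proof}
The set $Z_0=Z\cap\{\rho_{Z'}=D\}$ is closed in $H$, and consists of regular points by (M1). Since $\psi(\rho_{Z'})$ is a supersolution of $\mathcal L$, the strong maximum principle shows that $Z_0$ is open in $Z$.

Let $(X,Y)$ be any minimizing pair. Then $T_XZ=p^\perp$. The function $G-Dz(X)$ is nonnegative on $Z\times Z'$ and vanishes at $(X,Y)$. By \eqref{e:hess}, its Hessian there in the direction $(\xi,\eta^*)$ is
\[
\frac2t|\xi-\eta|^2+A(\xi,\xi)+A'(\eta^*,\eta^*)\ge0,\qquad \xi,\eta\in p^\perp ,
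\]
where $A,A'$ are nonzero multiples of the two second fundamental forms. On the diagonal $\xi=\eta$ this form is nonnegative and traceless, hence zero. So each $(\xi,\xi^*)$ lies in the kernel of the Hessian. Pairing it with $(\xi',0)$ gives $A=0$.

Thus $Z_0$ is totally geodesic. Being closed in $H$, it contains $\Pi\cap H$, where $\Pi$ is the tangent hyperplane at $X$. Symmetrically we obtain $\Pi'$ through $Y$.

The hyperbolic geodesic from $X$ to $Y$ is normal to $\Pi$ and $\Pi'$. If it is vertical, both hyperplanes are horizontal. Otherwise it is a circular arc, and both contain the axis of the circle, which is an $(n-1)$-plane in $\partial H$. In either case, the dilations and horizontal translations preserving both hyperplanes move the open geodesic arc through all of $W$. This gives the last assertion.
\end{proof}

\begin{theorem}\label{t:conn}
If $U$ is a minimizer in $H$, then $\Sigma_U$ and its regular part are connected.
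\end{theorem}

\begin{proof}
By (M3) it suffices to treat $\Sigma_U$. Suppose it is the union of two disjoint pieces $Z,Z'$. Let $D=\inf_{Z\times Z'}\rho$, and take a minimizing sequence of pairs. Dilate and translate so that the first point of each pair is $e$. By (M2), along a subsequence the transformed sets converge to a minimizer $V$. We may also assume that the transformed pieces converge to closed sets $Z_\infty,Z'_\infty$. Their union is $\Sigma_V$, and $\rho$ attains the minimum $D$ on $Z_\infty\times Z_\infty'$.

We claim that these sets are disjoint. Near a regular point of $\Sigma_V$ the approximating boundaries are connected graphs, so this point lies in only one of $Z_\infty,Z'_\infty$. The same therefore holds for each component of the regular set. The monotonicity formula, applied to each piece separately, shows that $Z_\infty$ and $Z'_\infty$ have positive $\Hn$ measure near each of their points. So regular points are dense in both, and a common point would contradict (M3).

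Thus $Z_\infty,Z'_\infty$ are pieces and $D>0$. Lemma \ref{l:rigid} gives a slab or wedge $W$ whose sides lie in $\Sigma_V$, and its last assertion shows that $W\cap\Sigma_V=\emptyset$. Passing to the complement if necessary, assume $W\subset V$.

If $W$ is a slab, removing its part above a large cube decreases the perimeter of $V$. If $W$ is a wedge, its opening is some $\beta<\pi$. In its cross-section take the trapezoid with vertices on the two sides at distances $\eps$ and $1$ from the edge. Remove from $V$ the product of this trapezoid with $(0,l)^{n-1}$. This set is compactly contained in $H$, and the perimeter changes by
\[
\big(2(1+\eps)\sin(\beta/2)-2(1-\eps)\big)\,l^{n-1}+O(l^{n-2}).
\]
This is negative for small $\eps$ and large $l$, a contradiction.
\end{proof}

\begin{corollary}\label{c:two}
Let $\Sigma$ be an area-minimizing boundary in $\R^{n+1}$. Its intersection with every open half-space is connected. If $\Sigma$ is nonempty and not a hyperplane, then every hyperplane cuts it into exactly two pieces.
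\end{corollary}

\begin{proof}
The first assertion follows from Theorem \ref{t:conn}. If $\Sigma$ lies in a closed half-space, so does a tangent cone at infinity. That cone is then a hyperplane of multiplicity one, and the monotonicity formula shows that $\Sigma$ is a hyperplane.
\end{proof}

\section{Three disjoint sets in a half-space}

Let $\mathcal X$ be the set of triples $T=(U_1,U_2,U_3)$ of pairwise disjoint minimizers. It is compact and metrizable by (M2), and $T\mapsto T/2$ is a homeomorphism of $\mathcal X$. We call $T$ \emph{full} if all three sets are nonempty, and we write $\Sigma_i=\Sigma_{U_i}$.

In a full triple the $\Sigma_i$ are nonempty and pairwise disjoint. Indeed, if two of them meet, they coincide by (M3) and Theorem \ref{t:conn}. The two sets then fill $H$ up to a null set, and the third is empty.

For a full triple, $\delta>0$ and $i\ne j$, let $h_{ij}$ be the function of Lemma \ref{l:sub} with $Z=\Sigma_i$ and $Z'=\Sigma_j$. Put
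\[
D_{ij}=\inf_{\Sigma_i\times\Sigma_j}\rho,\qquad M_{ij}(r)=\sup_{\Sigma_i\cap B_r}h_{ij}\quad(\sup\emptyset=0).
\]
The function $M_{ij}$ is nondecreasing, and it is positive for large $r$ if $\delta>D_{ij}$. Moreover,
\begin{equation}\label{e:M}
M_{ij}(r)\le Cr,\qquad M_{ij}(r)\le C_\delta\, M_{ji}(C_\delta r).
\end{equation}
For the second bound, pass from $X\in\Sigma_i$ with $h_{ij}(X)>0$ to a point $Y\in\Sigma_j$ realizing $\rho_{\Sigma_j}(X)$. Then $\rho_{\Sigma_i}(Y)\le\rho_{\Sigma_j}(X)$, and the two heights are comparable by \eqref{e:heights}.

We will rule out full triples as follows.
\begin{itemize}
\item At most large scales, one of the three sets has nearly disappeared (Lemma \ref{l:notfull}).
\item If $U_3$ has nearly disappeared, then $M_{31}M_{32}$ grows strictly faster than quadratically (Lemmas \ref{l:flat}--\ref{l:thin}).
\item Summing over dyadic scales contradicts the first bound in \eqref{e:M}.
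\end{itemize}
The selection of blow-up scales from a sum over dyadic scales also appears, for boundary Harnack inequalities, in \cite{AS}.

\begin{lemma}\label{l:notfull}
Let $\mu$ be a Borel probability measure on $\mathcal X$ that is invariant under $T\mapsto T/2$. Then the set of full triples has $\mu$-measure zero.
\end{lemma}

\begin{proof}
First, in a full triple $D_{12}$ and $D_{23}$ cannot both be attained. Otherwise, by Lemma \ref{l:rigid} and Theorem \ref{t:conn}, the $\Sigma_i$ are three horizontal hyperplanes or three half-hyperplanes with a common edge. The set bounded by the middle one then contains one of the other two boundaries, which contradicts disjointness.

Next, let $T$ be full and $\delta>D_{ij}$. Put $a_k=2^{-kn}\Hn(\{h_{ij}>0\}\cap B_{2^k})$. By \eqref{e:mv},
\[
M_{ij}(2^{k-1})\le C_1a_kM_{ij}(2^k),\qquad C_1=C_1(n).
\]
Let $\eta=1/(16C_1)$. At each $k$ with $a_k\le\eta$, the function $M_{ij}$ increases by a factor of at least $16$. Since $M_{ij}(2^k)\le C2^k$, these $k$ have upper density at most $1/4$. Note that $\eta$ does not depend on $\delta$.

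Now consider on $\mathcal X$ the Borel functions
\[
A_\tau(T)=\sum_i\Hn(\Sigma_i\cap B_1\cap\{z<\tau\}).
\]
They are uniformly bounded by \eqref{e:area}, and decrease to $0$ as $\tau\downarrow0$. Hence $\int A_\tau\,d\mu\to0$. Suppose that the full triples have positive measure. By Birkhoff's theorem there are a full triple $T$ and $\tau>0$ with
\[
\lim_{N\to\infty}\frac1N\sum_{k=1}^NA_\tau(2^{-k}T)<\frac\eta4 .
\]
So the $k$ with $A_\tau(2^{-k}T)\ge\eta$ also have upper density at most $1/4$.

For $m\in\mathbb N$, use $\delta=D_{12}+1/m$ for $h_{12}$ and $\delta=D_{23}+1/m$ for $h_{23}$. Choose $k_m$ outside the three exceptional sets. For the triple $2^{-k_m}T$, the set $B_1\cap\{z\ge\tau\}$ then contains a point of $\Sigma_1$ with $\rho_{\Sigma_2}<D_{12}+1/m$, and a point of $\Sigma_2$ with $\rho_{\Sigma_3}<D_{23}+1/m$. By (M2), a subsequential limit of $2^{-k_m}T$ is a full triple in which both infima are attained. This was excluded above.
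\end{proof}

We turn to minimizers that collapse onto $\partial H$. Below, $\nu$ is the outer unit normal.

\begin{lemma}\label{l:flat}
Let $U^k$ be minimizers converging to $\emptyset$, and let $R,\delta>0$.
\begin{itemize}
\item[(1)] $\int_{\Sigma_{U^k}\cap B_R}(1-\nu\cdot e)\,d\Hn\to0$. If $\chi_{\tr U^k}\to\tau$ weakly-$*$ in $L^\infty(\R^n)$, then $\Hn|_{\Sigma_{U^k}}\rightharpoonup\tau\,dx$ as measures on $\R^{n+1}$.
\item[(2)] If $V^k$ are nonempty minimizers, disjoint from $U^k$ and converging to $\emptyset$, then
$\Hn\big(\Sigma_{U^k}\cap B_R\cap\{\rho_{\Sigma_{V^k}}<\delta\}\big)\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
For a minimizer $U$ and almost every $r$, the divergence theorem gives
\[
\int_{\Sigma_U\cap B_r}\nu\cdot e\ge|\tr U\cap B_r'|-\Hn(U\cap\partial B_r).
\]
Subtract this from \eqref{e:comp} and integrate over $R<r<R+1$. We obtain
\[
\int_{\Sigma_U\cap B_R}(1-\nu\cdot e)\le2|U\cap B_{R+1}|.
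\]
Together with the identity $\int_{\Sigma_U}\zeta\,\nu\cdot e=\int_{\tr U}\zeta+\int_U\partial_z\zeta$ for test functions $\zeta$, this proves (1).

For (2), let $U,V$ be disjoint minimizers, and let $X\in\Sigma_U$ satisfy $\rho_{\Sigma_V}(X)<\delta$. With $B=\{\rho(X,\cdot)<\delta+1\}$, we claim that
\begin{equation}\label{e:excess}
\int_{\Sigma_U\cap B}(1-\nu\cdot e)+\int_{\Sigma_V\cap B}(1-\nu\cdot e)\ge c(n,\delta)\,z(X)^n .
\end{equation}
If not, normalize $X=e$ and apply (M2). We get disjoint minimizers whose boundaries meet $B$ and have $\nu=e$ there. Inside $B$ both are nonempty sets of the form $\{z<a\}$, so they intersect. This proves \eqref{e:excess}.

Now $B\subset B_{Cz(X)}(X)$ with $C=C(\delta)$. Apply Vitali's covering lemma to these balls and use \eqref{e:area}. The area in (2) is bounded by a constant times the sum of the integrals in (1) for $U^k$ and $V^k$, taken over $B_{(C+1)R}$.
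\end{proof}

Call a pair $S_1,S_2$ of measurable subsets of $\R^n$ \emph{admissible} if there are disjoint minimizers $U_1^k,U_2^k$, converging to $U_1,U_2$, such that for $i=1,2$ and all $R$
\[
S_i\subset\tr U_i\ \text{ a.e.},\qquad \big|\tr U_i^k\cap(S_1\cup S_2)\cap B_R'\big|\to0 .
\]
Thus over $S_i$ the set $U_i^k$ has a lower boundary which descends to $\partial H$. Admissible sets are essentially disjoint, and admissibility is invariant under dilations. The next lemma says that there must be a gap between them.

\begin{lemma}\label{l:gap}
There is $\eps_0=\eps_0(n)>0$ with the following property. If $S_1,S_2$ is admissible and $|S_i\cap B_1'|\ge\omega_n/16$ for $i=1,2$, then $|B_2'\setminus(S_1\cup S_2)|>\eps_0$.
\end{lemma}

\begin{proof}
Suppose that for each $m$ there is such a pair with a gap of measure at most $1/m$. We can choose a height $a_m<1/m$ and a large $k$ so that the sets $V_i^m:=U_i^k$ satisfy
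\[
|\tr V_i^m\cap B_2'|\le\frac2m,\qquad \int_{B_1'}\chi_{V_i^m}(x,a_m)\,dx\ge\frac{\omega_n}{20}.
\]
Integration along vertical lines gives
\begin{equation}\label{e:conc}
\Hn\big(\Sigma_{V_i^m}\cap(B_1'\times(0,1/m))\big)\ge\frac{\omega_n}{20}-\frac2m .
\end{equation}
Along a subsequence $V_i^m\to V_i$, and $V_1,V_2$ are disjoint. We will show that both traces contain almost all of $B_2'$, which is absurd. Fix $i$ and drop it from the notation.

Regard $V^m$ and $V$ as subsets of $\R^{n+1}$, so that their perimeters include their traces. By \eqref{e:comp}, for open $Q\Subset B_2$,
\begin{equation}\label{e:compm}
P(V^m;Q)\le\Hn(V^m\cap\partial Q)+4/m .
\end{equation}
Let $f$ be Lipschitz and $Q_a=\{f<a\}$. By lower semicontinuity and the coarea formula,
\begin{equation}\label{e:inward}
P(V;Q_a)\le\Hn(V\cap\{f=a\})\qquad\text{for a.e. $a$ with }Q_a\Subset B_2 .
\end{equation}

Let $K$ be the relatively closed set of $x\in B_2'$ such that $|V\cap B_r(x)|>0$ for all $r>0$. If $x\in B_2'\setminus K$, integrating \eqref{e:compm} over the radii of small balls shows that the area of $\Sigma_{V^m}$ near $x$ tends to $0$. Hence $K\ne\emptyset$ by \eqref{e:conc}.

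We claim that $K=B_2'$. Let $x_0\in B_2'\setminus K$ and $B'_R(x_0)\Subset B_2'$. Choose $r<R$ with $\overline{B'_r(x_0)}\cap K=\emptyset$, and set
\[
w(x)=\eps\big(\min\{|x-x_0|^{-n},r^{-n}\}-R^{-n}\big),\qquad f=|z|-w(x).
\]
For small $\eps$ we have $Q_0\Subset B_2$, and $V$ has no mass near the part of $\overline{Q_0}$ over $\overline{B_r'(x_0)}$. Since $\Delta|x|^{-n}>0$, the unit field $N=(-\nabla w,1)/\sqrt{1+|\nabla w|^2}$ has negative divergence for $r<|x-x_0|\le R$ when $\eps$ is small. For almost every $a<0$, the divergence theorem and \eqref{e:inward} give
\[
\int_{V\cap Q_a}\operatorname{div}N\ge\Hn(V\cap\{f=a\})-P(V;Q_a)\ge0 .
\]
So $|V\cap Q_0|=0$, and $K$ misses $B_R'(x_0)$. It follows that $B_2'\setminus K$ is both open and closed in $B_2'$, which proves the claim.

Finally, let $x\in B_2'$ and $v(r)=|V\cap B_r(x)|>0$. By \eqref{e:inward} and the isoperimetric inequality, $c\,v^{n/(n+1)}\le2v'$ for almost every small $r$. Thus $v(r)\ge cr^{n+1}$. So $V$ has positive density at every point of $B_2'$, and $\tr V$ contains almost all of $B_2'$.
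\end{proof}

\begin{lemma}\label{l:thin}
There are $\kappa,C>0$, depending only on $n$, with the following property. Let full triples $T^k$ converge to $(U_1,U_2,\emptyset)$. Fix $\delta>0$ and $\Lambda\ge4$, and assume that $M^k_{31}(\Lambda)$ and $M^k_{32}(\Lambda)$ are positive. Then
\[
\limsup_{k\to\infty}\frac{M^k_{31}(1)\,M^k_{32}(1)}{M^k_{31}(\Lambda)\,M^k_{32}(\Lambda)}\le C\Lambda^{-2-\kappa}.
\]
If $U_1$ or $U_2$ is empty, the left side is zero.
\end{lemma}

\begin{proof}
Pass to a subsequence realizing the upper limit. For $i=1,2$ let $v_i^k=h_{3i}^k/M_{3i}^k(\Lambda)$, so that $0\le v_i^k\le1$ on $\Sigma_3^k\cap B_\Lambda$. By Lemma \ref{l:flat}(1), along a further subsequence
\[
\chi_{\tr U_3^k}\rightharpoonup\tau,\qquad \Hn|_{\{v_i^k>0\}}\rightharpoonup\theta_i\,dx,\qquad v_i^k\,\Hn|_{\Sigma_3^k}\rightharpoonup g_i\,dx .
\]
The first two limits are global and the last is taken in $B_\Lambda$. We have $0\le g_i\le\theta_i\le\tau\le1$. Put $S_i=\{\theta_i=1\}$.

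\emph{The function $g_i$ is subharmonic in $B_\Lambda'$.} Use in \eqref{e:mv} a test function $\zeta$ supported in $B_\Lambda$ and independent of $z$ near $\partial H$. The height of $\Sigma_3^k\cap B_\Lambda$ tends to $0$. So for large $k$, on this set,
\[
|\Delta_{\Sigma_3^k}\zeta-\Delta_x\zeta|\le C_\zeta(1-\nu\cdot e).
\]
Lemma \ref{l:flat}(1) now gives $\int g_i\,\Delta_x\zeta\,dx\ge0$.

\emph{The function $g_i$ vanishes almost everywhere outside $S_i$.} Let $\bar v(x)$ be the upper limit of $v_i^k(X)$ as $k\to\infty$ and $X\to x$, with $v_i^k$ extended by zero off $\Sigma_3^k$. This function is upper semicontinuous. By \eqref{e:mv}, for small $r$,
\[
\bar v(x)\le\frac1{\omega_nr^n}\int_{B_r'(x)}g_i\le\Big(\sup_{\overline{B_r'(x)}}\bar v\Big)\frac1{\omega_nr^n}\int_{B_r'(x)}\theta_i .
\]
Letting $r\to0$ gives $\bar v\le g_i\le\theta_i\bar v$ almost everywhere. So $g_i=0$ almost everywhere on $\{\theta_i<1\}$.

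\emph{The pair $S_1,S_2$ is admissible.} On $S_1\cup S_2$ we have $\tau=1$. The three traces are essentially disjoint, so the traces of $U_1^k,U_2^k$ tend to zero locally in measure on $S_1\cup S_2$. It remains to show that $S_i\subset\tr U_i$. Almost every $x\notin\tr U_i$ is a Lebesgue point of $\theta_i$ at which $U_i$ has density zero. At such a point choose $r_m\to0$, and then $k_m$ so large that the sets $(U_i^{k_m}-x)/r_m$ and $(U_3^{k_m}-x)/r_m$ both converge to $\emptyset$, and
\[
r_m^{-n}\,\Hn\big(\{v_i^{k_m}>0\}\cap B_{r_m}(x)\big)\to\omega_n\theta_i(x).
\]
Lemma \ref{l:flat}(2) gives $\theta_i(x)=0$, so $x\notin S_i$.

Lemma \ref{l:gap} now applies to every dilate of $S_1,S_2$. Hence Lemma \ref{l:FH} in the appendix gives
\[
\int_{B_2'}g_1\int_{B_2'}g_2\le C\Lambda^{-2-\kappa}.
\]
By \eqref{e:mv}, $\limsup_k M_{3i}^k(1)/M_{3i}^k(\Lambda)\le\omega_n^{-1}\int_{B_2'}g_i$, and the estimate follows. If $U_i=\emptyset$, then $|S_i|=0$ and $g_i=0$.
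\end{proof}

\begin{theorem}\label{t:three}
An open half-space of $\R^{n+1}$ does not contain three pairwise disjoint inward minimizing sets of positive measure.
\end{theorem}

\begin{proof}
Suppose $E_1,E_2,E_3$ are such sets. We first enlarge them to a full triple. For a ball $Q\Subset H$, let $F$ minimize perimeter among sets equal to $E_1$ outside $Q$. Submodularity of perimeter gives
\[
P(F\cup E)\le P(F)+P(E)-P(E\cap F),\qquad P(F\setminus E)\le P(F)+P(E)-P(E\setminus F),
\]
with perimeters taken in a slightly larger ball. Since the $E_i$ are inward minimizing, $((F\cup E_1)\setminus E_2)\setminus E_3$ solves the same minimization problem. Let $Q$ exhaust $H$. In the limit we obtain a minimizer $U_1\supset E_1$ disjoint from $E_2$ and $E_3$. Replace $E_1$ by $U_1$, and repeat for $E_2$ and then $E_3$. This gives a full triple $T$.

Let $T^k=2^{-k}T$. Along some sequence $N_j\to\infty$, the uniform probability measures on $T^1,\dots,T^{N_j}$ converge weakly to an invariant measure $\mu$. Let $\mathcal E_1$ and $\mathcal E_2$ be the sets of triples with at least one and at least two empty members. Lemma \ref{l:notfull} says that $\mu(\mathcal E_1)=1$.

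With $\kappa$ from Lemma \ref{l:thin}, fix $\eps>0$ such that $(1-\eps)(3+\kappa)>3$. Read indices modulo $3$. Let $\mathcal O$ be the set of triples for which there are $i$, $X\in\Sigma_i\cap B_1$ and $Y\in\Sigma_{i+1}$ with
\[
z(X)>1/\delta,\qquad\rho(X,Y)<\delta-1 .
\]
This set is open by (M2). By invariance, the events $\{\Sigma_i\cap B_{2^m}\ne\emptyset\}$ all have the same measure. So $\mu$-almost surely every nonempty $\Sigma_i$ meets $B_1$. We can therefore fix $\delta$, larger than all the $D_{ij}$ of $T$, so that $\mu(\mathcal O\cup\mathcal E_2)>1-\eps$.

For the triple $T$ and this $\delta$, put $\mathcal M=M_{12}M_{23}M_{31}$. Let $L$ be a large integer, and let
\[
\mathcal G=\{T'\in\mathcal E_1:\ 2^{-L}T'\in\mathcal O\cup\mathcal E_2\}.
\]
By invariance, $\mu(\mathcal G)>1-\eps$. We claim that along every subsequence with $T^k\to T'\in\mathcal G$,
\begin{equation}\label{e:gain}
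\liminf_{k\to\infty}\frac{\mathcal M(2^{k+L})}{\mathcal M(2^k)}\ge2c\,2^{(3+\kappa)L},
\end{equation}
where $c>0$ depends only on $n$ and $\delta$.

After a cyclic relabeling, the third member of $T'$ is empty. Apply Lemma \ref{l:thin} to $T^k/C_\delta$ with $\Lambda=2^L/C_\delta^2$, and use \eqref{e:M} to pass from $M_{32}$ to $M_{23}$. For large $k$, the product $M_{23}M_{31}$ then grows between the radii $2^k$ and $2^{k+L}$ by a factor of at least $c'2^{(2+\kappa)L}$. If $T'\in\mathcal E_2$, this factor tends to infinity and \eqref{e:gain} holds. Otherwise $2^{-L}T'\in\mathcal O$, necessarily with $i=1$. Then for large $k$,
\[
M_{12}(2^{k+L})\ge\frac{\psi(\delta)-\psi(\delta-1)}\delta\,2^{k+L},\qquad M_{12}(2^k)\le C2^k ,
\]
and \eqref{e:gain} follows again.

Choose $k_0$ with $\mathcal M(2^{k_0})>0$. Call $k\ge k_0$ \emph{bad} if the quotient in \eqref{e:gain} is less than $c\,2^{(3+\kappa)L}$. The subsequential limits of $T^k$ along bad indices form a closed set $\mathcal F$ disjoint from $\mathcal G$. Every neighborhood of $\mathcal F$ contains $T^k$ for all but finitely many bad $k$. So the proportion of bad indices up to $N_j$ has upper limit at most $\mu(\mathcal F)<\eps$.

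Since $\mathcal M(r)\le Cr^3$, telescoping gives, for fixed $L$,
\[
\sum_{k=k_0}^{N_j}\log_2\frac{\mathcal M(2^{k+L})}{\mathcal M(2^k)}\le3LN_j+O(1).
\]
All terms are nonnegative. Dividing by $N_j$ and letting $j\to\infty$, we obtain
\[
(1-\eps)\big((3+\kappa)L+\log_2c\big)\le3L .
\]
This fails for large $L$, by the choice of $\eps$.
\end{proof}

\appendix
\section{A growth lemma}

We use the following known facts. Let $g\ge0$ be bounded and subharmonic in $B_\Lambda'$, and put $J(r)=\int_{B_r'}|\nabla g|^2|x|^{2-n}dx$. Then $J(\Lambda/2)\le C(n)\sup g^2$, and for almost every $r$,
\begin{equation}\label{e:ACF}
rJ'(r)\ge2\varphi(s(r))J(r),\qquad
\varphi(s)=\begin{cases}2(1-s),&s\ge\frac14,\\[2pt] \frac32+\frac12\log\frac1{4s},&s<\frac14.\end{cases}
\end{equation}
Here $s(r)$ is the fraction of $\partial B_r'$ on which $g>0$. This combines the differential inequality of Alt, Caffarelli and Friedman \cite{ACF} with the eigenvalue bound of Friedland and Hayman \cite{FH}. Continuity of $g$ is not needed; see \cite{Ve}.

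\begin{lemma}\label{l:FH}
Let $\eps_0>0$, and let $S_1,S_2\subset\R^n$ be essentially disjoint measurable sets. Suppose that for every $r>0$,
\begin{equation}\label{e:alt}
\min_i|S_i\cap B_r'|<\frac{\omega_nr^n}{16}\qquad\text{or}\qquad|B_{2r}'\setminus(S_1\cup S_2)|>\eps_0r^n .
\end{equation}
Let $\Lambda\ge4$, and let $0\le g_i\le1$ be subharmonic in $B_\Lambda'$ and zero almost everywhere outside $S_i$. Then
\[
\int_{B_2'}g_1\int_{B_2'}g_2\le C\Lambda^{-2-\kappa},
\]
where $\kappa,C>0$ depend only on $n$ and $\eps_0$.
\end{lemma}

\begin{proof}
Let $s_i(r)$ be the fraction of $\partial B_r'$ lying in $S_i$, and set
\[
\gamma=2(1-s_1-s_2)+\tfrac1{11}\chi_{\{\min(s_1,s_2)\le1/8\}} .
\]
The function $\varphi$ is decreasing and satisfies $\varphi(s)\ge2(1-s)$. The difference exceeds $1/11$ when $s\le1/8$. Hence $\varphi(s_1)+\varphi(s_2)\ge2+\gamma$.

Let $0<a<1$ and $I=\int_{ar}^{2r}\gamma(\sigma)\,d\sigma/\sigma$. In polar coordinates,
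\[
|B_{2r}'\setminus(S_1\cup S_2)|\le\omega_nr^n(a^n+n2^nI),\qquad |S_i\cap B_r'|\ge\frac{\omega_nr^n}8(1-a^n-11nI).
\]
Fix $a$ small. Then \eqref{e:alt} bounds $I$ from below by a positive constant independent of $r$. Summing over consecutive intervals gives
\[
\int_2^{\Lambda/2}\gamma(\sigma)\frac{d\sigma}\sigma\ge\kappa\log\Lambda-C .
\]
Let $J_i$ be the integral $J$ associated with $g_i$. Integrating \eqref{e:ACF}, we obtain
\[
J_1(2)J_2(2)\le C\Lambda^{-4-2\kappa}J_1(\Lambda/2)J_2(\Lambda/2)\le C\Lambda^{-4-2\kappa}.
\]
Finally, let $\bar g_i$ be the mean of $g_i$ on $B_2'$. Since $g_1g_2=0$, the Poincar\'e inequality gives
\[
|B_2'|\,\bar g_1\bar g_2=-\int_{B_2'}(g_1-\bar g_1)(g_2-\bar g_2)\le C\big(J_1(2)J_2(2)\big)^{1/2}.\qedhere
\]
\end{proof}

\end{document}
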